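\documentclass[reqno,a4paper]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbf A}
\newcommand{\LL}{\mathcal L}
\newcommand{\CC}{\mathcal C}
\newcommand{\KK}{\mathcal K}
\newcommand{\Pl}{P_{\le\lambda}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\begin{document}

\title[Yang-Mills on rough spacetimes]{Global well-posedness for the Yang-Mills equations on spacetimes with Lipschitz and rougher metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Yang-Mills equations in $3+1$ dimensions are globally well-posed for large data of finite energy when the metric only satisfies $\partial g\in L^2_tL^\infty_x$ locally. This includes all Lipschitz metrics, and no H\"older condition can replace it. The solution depends continuously on the data and on the metric, and weakly continuously under high frequency limits of the metric. Strichartz estimates lose derivatives on such backgrounds. We compensate for the loss by a null structure in the equation for the curvature, of the kind Pecher used for the Maxwell-Klein-Gordon system below the energy norm.
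\end{abstract}
\maketitle

\section{Introduction and main results}
\noindent We study the Yang-Mills equations
\begin{align}
\label{1}
&D_\mu\big(\sqrt{|g|}\,F^{\mu\nu}\big)=0\,,\\
\label{2}
&F_{\mu\nu}:=\partial_\mu A_\nu-\partial_\nu A_\mu+[A_\mu,A_\nu]\,,\qquad D_\mu:=\partial_\mu+[A_\mu,\cdot\,]
\end{align}
on $\R\times\Sigma$ with a continuous Lorentzian metric
\begin{equation}
\label{3}
g=-N^2dt^2+h_{jk}(dx^j+\beta^jdt)(dx^k+\beta^kdt)\,,\qquad h>0\,,\quad |\beta|_h<N\,.
\end{equation}
Here $\Sigma$ is a smooth connected oriented three-manifold without boundary. The potential $A=(A_0,\A)$ takes values in the Lie algebra $\mathfrak g$ of a compact group $G$ of unitary matrices. Our assumptions on the metric are:
\begin{itemize}
\item[(G1)] The first derivatives $\partial g$ belong locally to $L^2_tL^\infty_x$.
\item[(G2)] The union of the causal curves which join a compact set to a slice $\{t_0\}\times\Sigma$ is relatively compact.
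\end{itemize}
The second condition is global hyperbolicity. No bound at infinity is imposed.

The equations are invariant under the gauge transformations $U\cdot A=UAU^{-1}-dU\,U^{-1}$. We describe the curvature by $u=(Y,B)$, where
\begin{equation}
\label{4}
Y^j:=\sqrt{|g|}\,F^{j0}\,,\qquad B:=\curl\A+Q(\A)\,,\qquad Q(\A)^j:=\tfrac12\epsilon^{jkl}[A_k,A_l]\,.
\end{equation}
The Cauchy problem is posed in temporal gauge $A_0=0$ with data
\begin{equation}
\label{5}
\A(0)=a\,,\qquad Y(0)=y\,,\qquad \partial_jy^j+[a_j,y^j]=0\,.
\end{equation}
The energy is locally finite if $y$ and $b:=\curl a+Q(a)$ belong to $L^2_{loc}$.

On Minkowski space, Eardley and Moncrief \cite{EM} proved global existence for smooth data. Klainerman and Machedon \cite{KM} reached finite energy by means of null forms, and Oh \cite{O} gave a second proof. Local results at and below this level are due to Tao \cite{Tao} and Selberg and Tesfahun \cite{ST2}, among others. On smooth globally hyperbolic spacetimes, Chru\'sciel and Shatah \cite{CS} obtained global solutions for data in $H^3_{loc}\times H^2_{loc}$; see also Ghanem \cite{Gh}. Nicolas and Taujanskas \cite{NT} recently constructed finite energy solutions of the Maxwell-scalar field system on the Einstein cylinder by patching flat solutions. Null form estimates with variable coefficients were proved by Sogge \cite{So} for smooth metrics and by Tataru \cite{T2} for metrics with two derivatives.

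We ask whether the theorem of Klainerman and Machedon survives when the metric has only one derivative. This is the regularity of impulsive gravitational waves. In this situation the Riemann tensor, which enters the wave equation for $F$, is only a distribution, null geodesics need not be unique, and Strichartz estimates lose derivatives \cite{SmT1}. We know of no earlier well-posedness result for the Yang-Mills equations on such backgrounds.

Our argument shares some features with Pecher's work \cite{P} on the Maxwell-Klein-Gordon system, which builds on \cite{ST1}. There the field $F$ is estimated through its own equation, and the potential is allowed to be less regular than the field would suggest. The null structure supplies an angle, which is exchanged for distances to the light cone as in \cite{AFS}. The resulting gain is larger than finite energy requires, and \cite{P} uses the surplus to lower the regularity of the data. We keep the data at the energy level and spend a similar surplus on the metric. Since the product estimates in wave-Sobolev spaces are no longer available, we make the exchange by an integration by parts in time, in the manner of Shatah \cite{Sh}. The Strichartz estimate with loss follows Bahouri and Chemin \cite{BC} and Tataru \cite{T1}. Proving uniqueness in a weaker norm follows \cite{Z} and \cite{MN}, and localizing by Uhlenbeck's theorem follows \cite{KM}.

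To state the result we fix the topologies. Data $(a_n,y_n)$, defined on open sets which exhaust $\Sigma$, \emph{converge strongly (weakly)} if $(a_n,b_n,y_n)$ converges strongly (weakly) in $L^2_{loc}$. The phase space $\mathcal P$ consists of all strong limits of smooth data satisfying the constraint in (\ref{5}). Metrics of the form (\ref{3}) \emph{converge weakly} if $g_n\to g$ locally uniformly and $\partial g_n$ is locally bounded in $L^2_tL^\infty_x$. They \emph{converge strongly} if in addition $\partial g_n\to\partial g$ in $L^1_{loc}$. By mollification, every metric with (G1) is a strong limit of smooth metrics.

\begin{theorem}
\label{Theorem1}
The space $\mathcal P$ contains all $(a,y)\in H^1_{loc}\times L^2_{loc}$ which satisfy the constraint. Let $g$ fulfill (G1) and (G2), and let $(a,y)\in\mathcal P$. Then (\ref{1}), (\ref{2}), (\ref{5}) has a global distributional solution in temporal gauge,
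$$\A\in C^1(\R,L^2_{loc})\,,\qquad F\in C^0(\R,L^2_{loc})\,,$$
with the following properties.
\begin{itemize}
\item[(i)] Whenever smooth metrics converge strongly to $g$ and smooth data converge strongly to $(a,y)$, the classical solutions $(\A_n,u_n)$ converge to $(\A,u)$ in $L^2_{loc}$, locally uniformly in time. This determines the solution uniquely.
\item[(ii)] We have $(\A(t),Y(t))\in\mathcal P$ for all $t$, and the energy identity (\ref{8}) below holds.
\item[(iii)] The convergence in (i) also holds for strongly convergent sequences of metrics with (G1), (G2) and of data in $\mathcal P$.
\item[(iv)] If such metrics and data converge only weakly to $g$ and $(a,y)$, then $(\A_n(t),u_n(t))$ converges weakly in $L^2_{loc}$ to $(\A(t),u(t))$ for every $t$.
\end{itemize}
\end{theorem}

\noindent{\bf Remarks:}
\begin{itemize}
\item Condition (G1) admits metrics which are not Lipschitz. It is the bound which Smith and Tataru \cite{SmT2} obtain for quasilinear wave equations with data in $H^s(\R^3)$, $s>2$.
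\item Condition (G1) cannot be replaced by $g\in C^\alpha$ for any $\alpha<1$, even if $G=U(1)$. In the notation below take $\beta=0$, $\gamma=\mathrm{diag}(1,p(t),1)$ and $A=iw(t,x^3)dx^1$. Then (\ref{1}) becomes $\partial_t^2w=p(t)\partial_3^2w$. By \cite{CDS} there are a positive $p\in C^\alpha$ and smooth data for which this equation has no global distributional solution.
\item Part (iv) covers oscillations such as $g_n=g+n^{-1}\sin(n\varphi)\,g'$ with smooth $\varphi$ and $g'$. They leave no trace in the limiting equation.
\item As in \cite{O}, uniqueness in Theorem \ref{Theorem1} is among limits of smooth solutions. We prove unconditional uniqueness only for small solutions in Coulomb gauge (Theorem \ref{Theorem2}).
\item The proof shows that $\A(t)$ is locally gauge equivalent to an $H^1$ potential. We do not claim $H^1$ regularity in the temporal gauge itself.
\end{itemize}

We work with a first order form of the equations. Define symmetric $6\times6$ matrices by
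$$S(\xi)(Y,B)=\xi_jS^j(Y,B):=(\xi\times B,-\xi\times Y)\,,\qquad \Gamma:=\mathrm{diag}(\gamma,\gamma)-S(\beta)\,,$$
where $\gamma:=Nh/\sqrt{\det h}$. The condition $|\beta|_h<N$ is equivalent to $\Gamma>0$. We call the positive matrices of this form \emph{admissible}. They form a convex set, and each of them comes from a metric (\ref{3}). The first three components of $\Gamma u$ are
\begin{equation}
\label{6}
E:=\gamma Y-\beta\times B=(F_{0j})_j=\partial_t\A-\nabla A_0+[A_0,\A]\,.
\end{equation}
In any gauge, (\ref{1}) and the Bianchi identity read
\begin{equation}
\label{7}
\LL u:=\partial_tu+S^j\partial_j(\Gamma u)=-\CC(A,u)\,,\qquad \dv u=-[A_j,u^j]\,,
\end{equation}
where $\CC(A,u):=[A_0,u]+S^j[A_j,\Gamma u]$, and the divergence is taken of $Y$ and of $B$. With an invariant inner product on $\mathfrak g$ we have $\Gamma v\cdot\CC(A,v)=0$ for all $v$. Hence smooth solutions satisfy
\begin{equation}
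\label{8}
\partial_t(\Gamma u\cdot u)+\partial_j(\Gamma u\cdot S^j\Gamma u)=(\partial_t\Gamma)u\cdot u\,.
\end{equation}

Section 2 exhibits the null structure of $\CC(A,u)$. Section 3 proves a trilinear estimate for rough coefficients, and deduces uniqueness and the energy identity for small solutions in Coulomb gauge. Section 4 removes the smallness and the gauge condition.

\section{Null structure}
\noindent{\bf The linear system.}\\
Fix an admissible $\Gamma$ and let $M(\xi):=S(\xi)\Gamma$. This matrix is selfadjoint for the inner product $\Gamma v\cdot w$. Its range is
$$V(\xi):=\{(Y,B):\xi\cdot Y=\xi\cdot B=0\}\,.$$
From $\gamma v\times\gamma w=(\det\gamma)\gamma^{-1}(v\times w)$ we obtain, on $V(\xi)$,
$$M(\xi)=S(\xi)\gamma-\beta\cdot\xi\,,\qquad (S(\xi)\gamma)^2=q(\xi)^2\,,\qquad q(\xi)^2:=(\det\gamma)\,\xi\cdot\gamma^{-1}\xi\,.$$
Here $q(\xi)=N|\xi|_{h^{-1}}>|\beta\cdot\xi|$. Thus $M(\xi)$ has the three distinct double eigenvalues $\pm q(\xi)-\beta\cdot\xi$ and $0$. The spectral projections $\Pi_\pm(\xi)$, $\Pi_0(\xi)$ are smooth in $\Gamma$ and $\xi\neq0$. They satisfy
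$$\Pi_\pm(\xi)=\Pi_+(\pm\xi)\,,\qquad \Pi_++\Pi_-=1\ \text{ on }V(\xi)\,.$$

\medskip
\noindent{\bf Null structure of $\CC(A,u)$.}\\
Assume $\dv\A=0$ on $\R^3$, with the Euclidean divergence. By (\ref{4}) and (\ref{6}),
\begin{equation}
\label{9}
A=\KK u-(-\Delta)^{-1}\big(\dv[A_0,\A],\curl Q(\A)\big)\,,\quad \KK u:=(-\Delta)^{-1}(\dv E,\curl B)\,.
\end{equation}
For constant $\Gamma$ the operator $\KK$ has the symbol
$$K(\Gamma,\xi)u=(K_0u,K_1u,K_2u,K_3u)=i|\xi|^{-2}\big(\xi\cdot(\gamma Y-\beta\times B),\,\xi\times B\big)\,.$$
In a basis of $\mathfrak g$, the expression $\Gamma w\cdot\CC(\KK u,v)$ is therefore a linear combination of the following scalar forms, where now $u,v,w\in\mathbb C^6$ and the dot is bilinear:
\begin{equation}
\label{10}
(K_0u)\,(\Gamma w\cdot v)+(K_ju)\,(\Gamma w\cdot S^j\Gamma v)\,.
\end{equation}

\begin{lemma}
\label{null}
If $|\omega|=1$ and $u,v,w$ lie in the range of $\Pi_+(\omega)$, then (\ref{10}) with $K=K(\Gamma,\omega)$ vanishes.
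\end{lemma}
\begin{proof}
Differentiate $M\Pi_+=(q-\beta\cdot\xi)\Pi_+$ in $\xi$ and apply $\Pi_+$. This gives $\Gamma w\cdot S^j\Gamma v=(\partial_jq-\beta^j)\,\Gamma w\cdot v$. So it suffices to show
$$\omega\cdot(\gamma Y-\beta\times B)+(\omega\times B)\cdot(\nabla q-\beta)=0\,.$$
The two terms with $\beta$ cancel. The eigenvalue equation contains $qB=-\omega\times\gamma Y$, whence $q\,\omega\times B=\gamma Y-(\omega\cdot\gamma Y)\omega$. Now $\omega\cdot\nabla q=q$, and $\gamma Y\cdot\nabla q=q^{-1}(\det\gamma)\,Y\cdot\omega=0$. Thus $(\omega\times B)\cdot\nabla q=-\omega\cdot\gamma Y$.
\end{proof}

\noindent{\bf Resonances.}\\
For signs $\epsilon_i$ let $\omega_i:=\epsilon_i\xi_i/|\xi_i|$ and
$$\Omega:=\epsilon_1q(\xi_1)+\epsilon_2q(\xi_2)+\epsilon_3q(\xi_1+\xi_2)\,,\qquad \Omega':=\Omega-2\epsilon_3q(\xi_1+\xi_2)\,.$$
Expanding the quadratic form $q^2$, and measuring the angle with respect to it, we find
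\begin{equation}
\label{11}
\Omega\,\Omega'=2\epsilon_1\epsilon_2\,q(\xi_1)q(\xi_2)\big(1-\cos\angle(\omega_1,\omega_2)\big)\,.
\end{equation}

\section{Uniqueness in Coulomb gauge}
Let $\mathcal G$ be a compact convex set of admissible matrices. In this section $\Gamma:[0,1]\times\R^3\to\mathcal G$ is continuous and
$$\rho(t):=\|\partial_{t,x}\Gamma(t)\|_{L^\infty}\quad\text{satisfies}\quad\|\rho\|_{L^2(0,1)}\le1\,.$$
Constants may depend on $\mathcal G$ and $G$.

\begin{theorem}
\label{Theorem2}
There is $\delta>0$ with the following property. Let $(A,u)$ be a distributional solution of (\ref{4}), (\ref{6}), (\ref{7}) on $[0,1]\times\R^3$ with
\begin{equation}
\label{12}
\dv\A=0\,,\qquad \|\A\|_{L^\infty H^1}+\|A_0\|_{L^\infty\dot H^1}+\|u\|_{L^\infty L^2}\le\delta\,.
\end{equation}
Then $u\in C^0([0,1],L^2)$ and
\begin{equation}
\label{13}
\int\Gamma u\cdot u\,dx\,\Big|_0^t=\int_0^t\!\!\int(\partial_t\Gamma)u\cdot u\,dx\,dt\,.
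\end{equation}
Two such solutions with the same $\A(0)$ and $u(0)$ coincide.
\end{theorem}

The values at $t=0$ make sense because the equations give $\partial_t\A\in L^\infty L^2$ and $\partial_tu\in L^\infty H^{-1}$.

From now on, space-time norms are taken over $[0,T]\times\R^3$ with $T\le1$. Frequencies are dyadic numbers $\ge1$. We write $v_\lambda=P_\lambda v$ and $\Pl$ for the smooth Littlewood-Paley projections in $x$, with $P_1=P_{\le1}$, and $\mathbb P$ for the projection onto divergence free fields. An exponent $c+$ stands for $c+\varepsilon$ with arbitrarily small $\varepsilon>0$. For $s\in\{0,\frac13\}$ put
$$\|v\|_{(s)}:=\sup_\lambda\lambda^{-s}\|\Pl v\|_{L^\infty L^2}\,.$$

\begin{lemma}
\label{comm}
Let $P=p(D/\lambda)$ with $p\in C_0^\infty$, and let $\|v\|_{(s)}\le1$. Then $\|\Gamma v\|_{(s)}\lesssim1$, and for almost every $t$
$$\|[P,\Gamma]v\|_{L^2}+\lambda^{-\frac32}\|[P,\Gamma]v\|_{L^\infty}+\lambda^{-1}\|\nabla[P,\Gamma]v\|_{L^2}\lesssim\rho(t)\lambda^{s-1}\,.$$
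\end{lemma}
\begin{proof}
Split $v=P_{\le C\lambda}v+\sum_{\nu>C\lambda}v_\nu$. The kernel of $[P,\Gamma]$ is bounded by $\rho\lambda^{-1}$ times an $L^1$-normalized bump, and $\nabla[P,\Gamma]=[P,\Gamma]\nabla+[P,\nabla\Gamma]$. With Bernstein's inequality this settles the first part.

For $\nu>C\lambda$ we have $[P,\Gamma]v_\nu=P(\Gamma v_\nu)$. Only frequencies $\gtrsim\nu$ of $\Gamma$ contribute, so the $L^2$ norm is $\lesssim\rho\nu^{s-1}$. We sum over $\nu$ and use Bernstein's inequality again.

Finally, averaging over a time interval of length $|x-x'|\le1$ shows $|\Gamma(t,x)-\Gamma(t,x')|\lesssim|x-x'|^{1/2}$ for all $t$. The same argument then gives $\|[P,\Gamma]v\|_{L^\infty L^2}\lesssim\lambda^{s-1/2}$, hence $\|\Gamma v\|_{(s)}\lesssim1$.
\end{proof}

A \emph{wave of frequency $\lambda\ge2$} is a field $v$ with $\dv v=0$, with spatial Fourier support in $|\xi|\sim\lambda$, and with finite norm
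$$\|v\|_{Z_\lambda}:=\|v\|_{L^\infty L^2}+\lambda^{-\frac38}\|\LL v\|_{L^1L^2}\,.$$

\begin{lemma}
\label{str}
A wave of frequency $\lambda$ satisfies
$$\|v\|_{L^1L^\infty}\lesssim\lambda^{\frac54+}\big(\|v\|_{L^\infty L^2}+\lambda^{-\frac12}\|\LL v\|_{L^1L^2}\big)\,.$$
\end{lemma}
\begin{proof}
We may assume that $\lambda$ is large and that the bracket equals $1$. Divide $[0,T]$ into $O(\lambda^{1/2})$ intervals $J$ such that
$$\int_J(1+\rho)\,dt\le\lambda^{-1/2}\,,\qquad \int_J\|\LL v\|_{L^2}\,dt\le1\,.$$
Let $\zeta$ be a Schwartz function with compact Fourier support and $|\zeta|\ge1$ on the unit cube. For $x_k\in\lambda^{-1/2}\mathbb Z^3$ put $\zeta_k:=\zeta(\lambda^{1/2}(x-x_k))$. Let $\LL_k$ be the operator with the constant coefficient $\Gamma_k:=\Gamma(\min J,x_k)$. On $J$ we have $|\Gamma-\Gamma_k|\lesssim\lambda^{-1/2}+\rho|x-x_k|$ and
$$\LL_k(\zeta_kv)=\zeta_k\LL v+S^j\big((\partial_j\zeta_k)\Gamma_kv+\zeta_k(\Gamma_k-\Gamma)\partial_jv-\zeta_k(\partial_j\Gamma)v\big)\,.$$
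The $\ell^2_kL^2_x$ norm of the right side is $\lesssim\|\LL v\|_{L^2}+\lambda^{1/2}(1+\rho)$. Its integral over $J$ is $O(1)$.

The parts $\Pi_\pm(D)\zeta_kv$, formed with $\Gamma_k$, solve half wave equations with constant coefficients. Strichartz' estimate \cite{GV} and Bernstein's inequality give
$$\|e^{\pm itq(D)}f_\lambda\|_{L^2(J,L^\infty)}\lesssim\lambda^{1+}\|f_\lambda\|_{L^2}\,.$$
By Duhamel's formula these parts are $O(\lambda^{1+})$ in $\ell^2_kL^2(J,L^\infty)$. The part $\Pi_0(D)\zeta_kv$ is a multiplier of order $-1$ applied to $\dv(\zeta_kv)=\nabla\zeta_k\cdot v$. It is $O(\lambda)$ in this norm by Bernstein's inequality.

Since $|v|\le\sup_k|\zeta_kv|$, we obtain $\|v\|_{L^1(J,L^\infty)}\lesssim|J|^{1/2}\lambda^{1+}\lesssim\lambda^{\frac34+}$. Now sum over $J$.
\end{proof}

The next estimate is the main tool. In $K(\Gamma,D)$ the coefficients $\Gamma(t,x)$ stand to the left of the Fourier multipliers. Lemma \ref{str} alone would give the bound $\mu^{\frac54+}$. For $\mu\sim\Lambda$ we need an exponent below $1$, and we obtain $\frac78+$.

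\begin{theorem}
\label{Theorem3}
Let $u,v,w$ be waves of norm at most $1$. Let $\mu$ be the smallest and $\Lambda$ the largest of their frequencies, and assume that the two largest are comparable. If $\lambda_u$ is the frequency of $u$, then
$$\lambda_u\Big|\iint (K_0(\Gamma,D)u)(\Gamma w\cdot v)+(K_j(\Gamma,D)u)(\Gamma w\cdot S^j\Gamma v)\,dx\,dt\Big|\lesssim\mu^{\frac12+}\Lambda^{\frac38}\,.$$
\end{theorem}
\begin{proof}
Rename the waves $v_1,v_2,v_3$ so that their frequencies are $\lambda_1=\mu$ and $\lambda_2\sim\lambda_3\sim\Lambda$. By Bernstein's inequality we may assume that $\mu$ is large. Let $\theta\sim\mu^{-3/8}$ be dyadic.

\smallskip
\noindent{\bf Step 1: Smoothing the coefficients.}
Convolve $\Gamma$ in $x$ with a nonnegative Schwartz function of integral $1$ and Fourier support in $|\xi|\le c\theta\Lambda$, where $c$ is small. This preserves $\mathcal G$ and the bound $\rho$, and it changes $\Gamma$ by $O(\rho/(\theta\Lambda))$. The expression to be estimated changes by $O(\mu^{3/2}/(\theta\Lambda))=O(\mu^{7/8})$. Each $\LL v_i$ changes by $O(\theta^{-1})=O(\mu^{3/8})$ in $L^1L^2$. So we may assume that $\Gamma$ has this Fourier support.

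\smallskip
\noindent{\bf Step 2: Angular decomposition.}
Let $m(\Gamma,\xi_1,\xi_2,\xi_3)$ be a symbol with values in trilinear forms, and let $\Phi$ be its inverse Fourier transform in the $\xi_i$. Define
$$\mathcal B_m(t):=\iint\Phi(\Gamma(t,x),y)\big[v_1(t,x-y_1),v_2(t,x-y_2),v_3(t,x-y_3)\big]\,dy\,dx\,.$$
We have to estimate $\int\mathcal B_m\,dt$, where $m$ is $\lambda_u$ times (\ref{10}), cut off to $|\xi_i|\sim\lambda_i$. This symbol is a cubic polynomial in $\Gamma$. Hence only the region $|\xi_1+\xi_2+\xi_3|\le3c\theta\Lambda$ contributes.

Decompose $m$ smoothly and dyadically according to the angle $\vartheta\in[\theta,1]$ between the \emph{lines} through $\xi_1$ and $\xi_2$. The piece $\vartheta=\theta$ contains all smaller angles. Then decompose $\xi_2$ into double cones of aperture $\vartheta$, whose axes $\ell$ are unit vectors separated by $\gtrsim\vartheta$.

On the contributing region, $\xi_3$ lies within the angle $O(\vartheta)$ of $\pm\ell$. We insert a smooth cutoff to such a double cone. We also insert a cutoff to $|\xi_1+\xi_2+\xi_3|\le c'\Lambda$, with $c'$ so small that $|\xi_1+\xi_2|\sim\Lambda$. Neither cutoff changes the integral. Finally, since $\dv v_i=0$, we may insert $\Pi_+(\xi_i)+\Pi_-(\xi_i)$ in front of each $v_i$. From now on $m$ denotes one of the resulting pieces, with data $\vartheta,\ell$ and signs $\epsilon_1,\epsilon_2,\epsilon_3$.

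Use the coordinates $\xi_i=\lambda_i(\sigma_i\ell+\vartheta\eta_i)$ with $\eta_i\perp\ell$. We say that a symbol with the support just described has \emph{size $\varrho$} if it and all its derivatives in $(\Gamma,\sigma_i,\eta_i)$ are $O(\varrho)$. The piece $m$ has size $1$. The kernel of a symbol of size $\varrho$ satisfies
\begin{equation}
\label{14}
|\Phi|+|\partial_\Gamma\Phi|+\sum_i\vartheta|y_i||\nabla_{y_i}\Phi|\lesssim\varrho\,\varphi_1(y_1)\varphi_2(y_2)\varphi_3(y_3)\,,
\end{equation}
where $\varphi_i(y):=\vartheta^2\lambda_i^3(1+\lambda_i|y\cdot\ell|+\vartheta\lambda_i|y|)^{-10}$. We have $\|\varphi_i\|_{L^1}\lesssim1$ and $\|\varphi_1\|_{L^2}\lesssim\vartheta\mu^{3/2}$. So a trilinear integral in functions $f_1,f_2,f_3$, whose kernel is bounded by the right side of (\ref{14}), is
\begin{equation}
\label{15}
\lesssim\varrho\,\min\big(\|f_1\|_{L^\infty},\vartheta\mu^{\frac32}\|f_1\|_{L^2}\big)\|f_2\|_{L^2}\|f_3\|_{L^2}\,.
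\end{equation}
Let $f^\ell$ be the restriction of $f$, in Fourier space, to the double cone of aperture $C\vartheta$ around $\ell$. Then $\sum_\ell\|f^\ell\|_{L^2}^2\lesssim\|f\|_{L^2}^2$.

\smallskip
\noindent{\bf Step 3: The size of $m/\Omega$.}
Fix a small constant $\vartheta_0$. If $\vartheta<\vartheta_0$, each $\omega_i$ is within $O(\vartheta)$ of $\ell$ or of $-\ell$, and we split the support of $m$ accordingly. Note that $\Omega'/\Lambda$ has bounded derivatives in our coordinates.\\
{\bf Case 1:} $\vartheta\ge\vartheta_0$, or $\omega_1$ is close to $-\omega_2$.\\
Then $1-\cos\angle(\omega_1,\omega_2)\sim1$. By (\ref{11}), $m/\Omega$ has size $\mu^{-1}$.\\
{\bf Case 2:} $\omega_1$ and $\omega_2$ are close to $-\omega_3$.\\
As $\xi_1+\xi_2$ is close to $-\xi_3$, the sum $\epsilon_1q(\xi_1)+\epsilon_2q(\xi_2)$ is close to $\epsilon_3q(\xi_1+\xi_2)$. Thus $|\Omega|\sim\Lambda$, and $m/\Omega$ has size $\Lambda^{-1}$.\\
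{\bf Case 3:} All $\omega_i$ are close to each other.\\
Apart from the cutoffs and radial factors, $m$ is a smooth function of $\Gamma,\omega_1,\omega_2,\omega_3$. It vanishes for $\omega_1=\omega_2=\omega_3$ by Lemma \ref{null}. Hence $m$ has size $\vartheta$.\\
{\bf Case 3a:} $\vartheta>\theta$.\\
The function $\vartheta^{-2}(1-\cos\angle(\omega_1,\omega_2))$ has bounded derivatives and is bounded from below. By (\ref{11}), $m/\Omega$ has size $(\mu\vartheta)^{-1}$.\\
{\bf Case 3b:} $\vartheta=\theta$.\\
Here we estimate directly. By (\ref{15}) and Lemma \ref{str}, these pieces contribute at most
$$\theta\int\|v_1\|_{L^\infty}\sum_\ell\|v_2^\ell\|_{L^2}\|v_3^\ell\|_{L^2}\,dt\lesssim\theta\mu^{\frac54+}\lesssim\mu^{\frac78+}\,.$$

\noindent{\bf Step 4: Integration by parts in time.}
In all cases except 3b, the symbol $n:=m/\Omega$ has size $\varrho=(\mu\vartheta)^{-1}$. Then (\ref{15}) is $\lesssim\mu^{1/2}\prod_i\|f_i\|_{L^2}$. We differentiate $\mathcal B_n$ in $t$ and substitute $\partial_tv_i=\LL v_i-S^j\partial_j(\Gamma v_i)$. In the last term we write
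$$\Gamma(x-y_i)=\Gamma(x)+\big(\Gamma(x-y_i)-\Gamma(x)\big)\,.$$
Because $n$ contains the projections $\Pi_{\epsilon_i}$, the three terms with $\Gamma(x)$ add up to $-i\mathcal B_{\widetilde\Omega n}$, where $\widetilde\Omega:=\sum_i(\epsilon_iq(\xi_i)-\beta\cdot\xi_i)$. By Taylor's formula,
$$\widetilde\Omega n=m+(\xi_1+\xi_2+\xi_3)\cdot n'$$
with $n'$ of size $\varrho$. Therefore $i\mathcal B_m+\frac{d}{dt}\mathcal B_n$ is a sum of the following terms.
\begin{itemize}
\item[(a)] $\mathcal B_n$ with one $v_i$ replaced by $\LL v_i$.
\item[(b)] The term in which $\partial_t$ falls on $\Gamma$ in the kernel, and the term with $n'$. In the latter we integrate by parts in $x$, so that the derivative also falls on $\Gamma$. By (\ref{14}) both gain a factor $\rho(t)$.
\item[(c)] The terms with $\Gamma(x-y_i)-\Gamma(x)=O(\rho|y_i|)$. We move $\partial_j$ onto the kernel by integrating by parts in $y_i$. By (\ref{14}) they carry the factor $\rho(t)\vartheta^{-1}$.
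\end{itemize}
Each of these terms is unchanged if its second and third arguments $f$ are replaced by $f^\ell$. For (c) this holds because multiplication by $\Gamma$ shifts frequencies by at most $c\theta\Lambda$. We integrate in time, apply (\ref{15}), and sum over $\ell$ by Cauchy-Schwarz. Including the boundary terms we obtain
$$\sum_\ell\Big|\int_0^T\mathcal B_m\,dt\Big|\lesssim\mu^{\frac12}\big(1+\Lambda^{\frac38}+\vartheta^{-1}\big)\lesssim\mu^{\frac12}\Lambda^{\frac38}\,.$$
There are $O(\log\mu)$ values of $\vartheta$, so the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Theorem2}]
We first decompose rough solutions into waves and small remainders.

\smallskip
\noindent{\bf Claim 1:} Let $\kappa\in\{\frac38,\frac12\}$ and $\|v\|_{(s)}\le1$. Assume that for all $\lambda$
\begin{equation}
\label{16}
\|\Pl\LL v\|_{L^1L^2}+\|\Pl\dv v\|_{L^1L^2}\le\lambda^{s+\kappa}\,.
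\end{equation}
Let $P=p(D/\nu)$ with $p\in C_0^\infty(\R^3\setminus\{0\})$, and put $v^P:=\mathbb PPv$. Then
$$\|v^P\|_{L^\infty L^2}+\nu^{-\kappa}\|\LL v^P\|_{L^1L^2}\lesssim\nu^s\,.$$
Each of the functions
$$Pv-v^P\,,\qquad P(\Gamma v)-\Gamma v^P\,,\qquad \nu P\KK v-\nu K(\Gamma,D)v^P$$
is a remainder $r$ in the sense that
\begin{equation}
\label{17}
\|r\|_{L^1L^2}+\nu^{-\frac32}\|r\|_{L^1L^\infty}\lesssim\nu^{s+\kappa-1}\,.
\end{equation}
In particular $Pv$, $P(\Gamma v)$ and $\nu P\KK v$ are $O(\nu^{s+\frac54+})$ in $L^1L^\infty$.

\smallskip
The first remainder is $\nabla\Delta^{-1}P\dv v$, so (\ref{17}) follows from (\ref{16}). The second is $[P,\Gamma]v+\Gamma(Pv-v^P)$, and Lemma \ref{comm} applies. The third reduces to the first two, with $P$ replaced by $\nu P(-\Delta)^{-1}\partial_j$. The range of $S^j\partial_j$ is divergence free, so that
$$\LL v^P=\mathbb PP\LL v+S^j\partial_j[\Gamma,P]v-S^j\partial_j\big(\Gamma(Pv-v^P)\big)\,.$$
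This is $O(\nu^{s+\kappa})$ in $L^1L^2$. The last assertion follows from Lemma \ref{str}.

\smallskip
We call a pair $(\mathcal A,v)$ \emph{controlled of order $s$ and size $1$} if (\ref{16}) holds with $\kappa=\frac38$ and, for all $\nu\ge2$,
\begin{gather}
\label{18}
\|v\|_{(s)}\le1\,,\qquad\|P_1\mathcal A\|_{L^\infty L^\infty}\le1\,,\qquad\|P_\nu\mathcal A\|_{L^\infty L^2}\le\nu^{s-1}\,,\\
\label{19}
\nu\|P_\nu(\mathcal A-\KK v)\|_{L^1L^2}\le\nu^{s-\frac58}\,.
\end{gather}
Other sizes are defined by homogeneity. Let $(A,u)$ and $(A',u')$ be two solutions with (\ref{12}) and the same data. Put
$$\tilde A:=A-A'\,,\qquad\tilde u:=u-u'\,,\qquad d:=\|\tilde u\|_{(1/3)}<\infty\,.$$

\noindent{\bf Claim 2:} The pairs $(A,u)$ and $(A',u')$ are controlled of order $0$ and size $O(\delta)$. The pair $(\tilde A,\tilde u)$ is controlled of order $\frac13$ and size $O(d)$.

\smallskip
For the solutions themselves (\ref{18}) follows from (\ref{12}). For the difference let
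$$X:=\|P_1\tilde A_0\|_{L^\infty L^6}+\|P_1\tilde\A\|_{L^\infty L^2}+\sup_{\nu\ge2}\nu^{\frac23}\|P_\nu\tilde A\|_{L^\infty L^2}<\infty\,.$$
This bounds $\tilde\A$ in $L^\infty L^3$ and $\tilde A_0$ in $L^\infty(L^6+L^3)$. Hence the differences of the quadratic terms $[A_0,\A]$ and $Q(\A)$ are $O(\delta X)$ in $L^\infty L^2$. By (\ref{9}) and Lemma \ref{comm}, the first and third terms of $X$ are $\lesssim d+\delta X$. So is the second, because $\partial_t\A=\mathbb P(E-[A_0,\A])$ and $\tilde\A(0)=0$. For small $\delta$ we conclude $X\lesssim d$, which gives (\ref{18}).

We now suppress the sizes. Note that
$$\LL\tilde u=-\CC(A,\tilde u)-\CC(\tilde A,u')\,,$$
and that $\dv\tilde u$ has the same form. Thus in both cases the terms in (\ref{16}) are products of a potential $\mathcal A$ of order $s_1$ and a field $f$ of order $s_2$, with $s_1+s_2=s$. Here $f$ is $v$ or $\Gamma v$ for one of the three fields $v=u,u',\tilde u$. Bernstein's inequality gives
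\begin{equation}
\label{20}
\|\Pl(\mathcal A_{\nu_1}f_{\nu_2})\|_{L^1L^2}\lesssim\nu_1^{s_1-1}\nu_2^{s_2}\min(\lambda,\nu_1,\nu_2)^{\frac32}\,.
\end{equation}
The left side vanishes unless $\nu_1,\nu_2\lesssim\lambda$ or $\nu_1\sim\nu_2$. Summing, we obtain (\ref{16}) with $\kappa=\frac12$, so that Claim 1 applies.

The quadratic terms in (\ref{9}) are bounded in $L^\infty L^3$, and their differences in $L^\infty L^2$. Thus they contribute $O(\nu^{s+1/4})$ to $\mathcal A_\nu$ in $L^\infty L^\infty$. Altogether, for each of the three pairs and its order $s$,
\begin{equation}
\label{21}
\|f_\nu\|_{L^1L^\infty}+\nu\|\mathcal A_\nu\|_{L^1L^\infty}\lesssim\nu^{s+\frac54+}\,.
\end{equation}
We may now replace the last factor in (\ref{20}) by $\min(\lambda^{3/2},\nu_1^{5/4+},\nu_2^{5/4+})$. The terms with $\nu_1,\nu_2\lesssim\lambda$ then sum to $O(\lambda^{s+\frac14+})$. The other terms sum to
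$$\sum_{\nu\gtrsim\lambda}\nu^{s-1}\min(\lambda^{\frac32},\nu^{\frac54+})\lesssim\lambda^{\frac65(s+\frac14)+}\lesssim\lambda^{s+\frac38}\,,$$
since $\frac s5+\frac3{10}\le\frac{11}{30}<\frac38$. This proves (\ref{16}) with $\kappa=\frac38$.

In the same way we treat a product of two potentials whose orders add up to $s$, placing the factor of lower frequency in $L^1L^\infty$. At large frequency $\nu$ the product is $\lesssim\sum_{\nu'\gtrsim\nu}\nu'^{\,s-\frac34+}\lesssim\nu^{s-\frac58}$ in $L^1L^2$. For bounded $\nu$ we use the $L^\infty L^2$ bound of the quadratic terms. By (\ref{9}) this proves (\ref{19}).

\smallskip
\noindent{\bf Claim 3:} Let $\mathcal A$, $v$, $w$ belong to controlled pairs of orders $s_1,s_2,s_3$ and size $1$. Put $z:=\Pl(\Gamma\Pl w)$ and
$$I:=\iint z_{\nu_3}\cdot\big([P_{\nu_1}\mathcal A_0,v_{\nu_2}]+S^j[P_{\nu_1}\mathcal A_j,(\Gamma v)_{\nu_2}]\big)\,dx\,dt\,.$$
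Then $I=0$ unless $\nu_3\lesssim\lambda$ and the two largest $\nu_i$ are comparable. With $\mu:=\min\nu_i$ and $\Lambda:=\max\nu_i$ we have
\begin{equation}
\label{22}
|I|\lesssim\nu_1^{s_1-1}\nu_2^{s_2}\nu_3^{s_3}\,\min\big(\mu^{\frac54+},\mu^{\frac12+}\Lambda^{\frac38}\big)\,.
\end{equation}

The first assertion follows from the Fourier supports. For $\mu=1$ the estimate is H\"older's inequality. Let $\mu\ge2$ and write
$$z_{\nu_3}=P_{\nu_3}\Pl^2(\Gamma w)+P_{\nu_3}\Pl[\Gamma,\Pl]w\,.$$
The second term satisfies (\ref{17}) by Lemma \ref{comm}. By Claim 1 and (\ref{19}), each factor of $I$ is therefore the sum of a remainder and of the factor which appears in Theorem \ref{Theorem3}.

Divide the factors by $\nu_1^{s_1-1}$, $\nu_2^{s_2}$ and $\nu_3^{s_3}$. At frequency $\nu$, each factor and its wave part are then $O(1)$ in $L^\infty L^2$, $O(\nu^{3/2})$ in $L^\infty L^\infty$ and $O(\nu^{5/4+})$ in $L^1L^\infty$. This gives the bound $\mu^{5/4+}$.

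For the other bound we replace the factors by their wave parts one at a time. A remainder at the lowest frequency contributes $O(\mu^{7/8})$. A remainder at another frequency contributes $O(\Lambda^{-5/8}\mu^{3/2})$. Both are $\lesssim\mu^{1/2}\Lambda^{3/8}$. Theorem \ref{Theorem3} estimates the term with three waves.

\smallskip
\noindent{\bf Claim 4:} For all $\lambda$,
$$\Big|\iint\Gamma\Pl\tilde u\cdot\Pl\CC(\tilde A,u')\,dx\,dt\Big|\lesssim\delta d^2\lambda^{\frac23}\,.$$

We sum (\ref{22}) with $(s_1,s_2,s_3)=(\frac13,0,\frac13)$. The geometric mean with weights $\frac29$ and $\frac79$ bounds the minimum in (\ref{22}) by $\mu^{\frac23+}\Lambda^{\frac7{24}}$.\\
{\bf Case 1:} $\nu_1=\mu$.\\
Then $\nu_3\sim\Lambda\lesssim\lambda$, and $|I|\lesssim\delta d^2\Lambda^{\frac58+}$.\\
{\bf Case 2:} $\nu_1\sim\Lambda$.\\
Since $\mu\le\nu_3\lesssim\min(\lambda,\Lambda)$, we get $|I|\lesssim\delta d^2\Lambda^{-\frac38}\min(\lambda,\Lambda)^{1+}$.\\
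In both cases the sum is $\lesssim\delta d^2\lambda^{\frac58+}$.

\smallskip
\noindent{\bf Claim 5:} If $v$ belongs to a controlled pair of order $s$ and size $1$, then
$$\Big|\iint\Gamma\Pl v\cdot\Pl\CC(A,v)\,dx\,dt\Big|\lesssim\delta\lambda^{2s-\frac1{80}}\,.$$

For bounded $\lambda$ this follows from (\ref{20}). For large $\lambda$ let $A^{lo}:=\sum_{\nu\le\lambda^{7/9}}P_\nu A$. We have $\Gamma\Pl v\cdot\CC(A^{lo},\Pl v)=0$. So in the contribution of $A^{lo}$ only the commutators of $\Pl$ with $A^{lo}$ and with $\Gamma$ remain. By (\ref{21}) and Lemma \ref{comm} they contribute
$$\lesssim\lambda^{2s-1}\big(\|\nabla A^{lo}\|_{L^1L^\infty}+\|A^{lo}\|_{L^\infty L^\infty}\big)\lesssim\delta\lambda^{2s-\frac1{36}+}\,.$$
For $\nu_1>\lambda^{7/9}$ we use the second bound in (\ref{22}).\\
{\bf Case 1:} $\nu_1=\mu$.\\
Then $\Lambda\lesssim\lambda$, and $|I|\lesssim\delta\lambda^{2s}\lambda^{-\frac7{18}+\frac38+}=\delta\lambda^{2s-\frac1{72}+}$. There are $O(\log^3\lambda)$ such terms.\\
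{\bf Case 2:} $\nu_1\sim\Lambda$.\\
Then $|I|\lesssim\delta\Lambda^{s-\frac58}\min(\lambda,\Lambda)^{s+\frac12+}$. The sum over $\Lambda\ge\lambda^{7/9}$ and the remaining frequencies is $\lesssim\delta\lambda^{2s-\frac7{72}+}$.\\
This proves Claim 5.

\smallskip
We now finish the proof. Since $\int f\cdot S^j\partial_jf\,dx=0$ for $f\in H^1$, we have for $v=u$ and $v=\tilde u$
\begin{align*}
\frac d{dt}\int\Gamma\Pl v\cdot\Pl v\,dx={}&\int(\partial_t\Gamma)\Pl v\cdot\Pl v\,dx\\
&+2\int\Gamma\Pl v\cdot\big(\Pl\LL v+S^j\partial_j[\Gamma,\Pl]v\big)\,dx\,.
\end{align*}
Take $v=u$, integrate over $[0,T]$ and let $\lambda\to\infty$. The nonlinear term tends to zero by Claim 5. The operators $\nabla[\Gamma(t),\Pl]$ are $O(\rho(t))$ on $L^2$ and tend to zero on $H^1$. So the commutator term also tends to zero, by dominated convergence. This proves (\ref{13}). Together with the weak continuity of $u$, it implies $u\in C^0([0,1],L^2)$.

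Now take $v=\tilde u$. Lemma \ref{comm} and Claims 4 and 5, applied on subintervals of $[0,T]$, give
$$\|\Pl\tilde u\|_{L^\infty L^2}^2\lesssim(T^{\frac12}+\delta)\,\lambda^{\frac23}d^2\,.$$
Hence $d^2\lesssim(T^{1/2}+\delta)d^2$. If $T$ and $\delta$ are small, then $d=0$ and $X=0$. Finitely many such steps cover $[0,1]$.
\end{proof}

\section{Proof of Theorem \ref{Theorem1}}
We use two known results.
\begin{itemize}
\item[(CS)] On a smooth globally hyperbolic four-dimensional spacetime, smooth data which satisfy the constraint on a Cauchy surface have a global smooth solution \cite{CS}. In temporal gauge it is unique, and it obeys the usual domain of dependence property.
\item[(U)] If $a$ is an $H^1$ potential on a ball and $\|b\|_{L^2}$ is small, then there is a gauge transformation $U\in H^2$ such that $\|U\cdot a\|_{H^1}\lesssim\|b\|_{L^2}$, $\dv(U\cdot a)=0$, and the normal component of $U\cdot a$ vanishes on the boundary \cite{U}. If $a$ is smooth, then $U$ is smooth in the interior.
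\end{itemize}

\begin{lemma}
\label{dense}
Every pair $(a,y)\in H^1_{loc}\times L^2_{loc}$ which satisfies the constraint belongs to $\mathcal P$.
\end{lemma}
\begin{proof}
Fix a smooth Riemannian metric on $\Sigma$ and use it to identify $y$ with a one-form. Let $\mathcal O=\Sigma$ if $\Sigma$ is compact. Otherwise let $\mathcal O$ be any relatively compact smooth domain. Choose smooth $(a_n,y_n)\to(a,y)$ in $H^1\times L^2(\mathcal O)$, and write $D_n$ for the covariant gradient of $a_n$.

Let $D_nf_n$ be the orthogonal projection of $y_n$ onto $D_nH^1_0(\mathcal O)$. Then $y_n-D_nf_n$ is smooth and satisfies the constraint. The constraint for $(a,y)$ gives
$$\|D_nf_n\|_{L^2}^2=\int(y_n-y)\cdot D_nf_n+y\cdot[a_n-a,f_n]=o(1)\big(\|D_nf_n\|_{L^2}+\|f_n\|_{L^6}\big)\,.$$
So it suffices to have $\|f_n\|_{L^6}\lesssim\|D_nf_n\|_{L^2}$. If $\mathcal O$ has a boundary, this follows from $|\nabla|f||\le|D_nf|$ and Sobolev's inequality.

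If $\Sigma$ is compact, we take $f_n\perp\ker D_n$. By Rellich's theorem the inequality holds uniformly in $n$, provided that every element of $\ker D$ is an $L^2$ limit of elements of $\ker D_n$. Here $D$ is the covariant gradient of $a$. We arrange this as follows.

Let $\Xi=(\Xi_1,\dots,\Xi_l)$ be a basis of $\ker D$. Then $\Xi\in H^2$. Invariant polynomials of $\Xi$ are constant, so $\Xi$ takes values in a single orbit of $G$ in $\mathfrak g^l$. Choose smooth maps $\Xi^n$ into this orbit with $\Xi^n\to\Xi$ in $H^2$. The map $Z\mapsto[Z,\Xi^n]$ from $\mathfrak g$ onto the tangent space of the orbit has a right inverse $R(\Xi^n)$, which is a smooth function of $\Xi^n$. Replace $a_n$ by
$$a_n-R(\Xi^n)\big(d\Xi^n+[a_n,\Xi^n]\big)\,.$$
The correction tends to zero in $H^1$, and now $D_n\Xi^n=0$.
\end{proof}

\begin{lemma}
\label{coul}
Let $A$ be a solution in temporal gauge on $[0,1]\times\R^3$, smooth in $t$ with values in every $H^l$. Assume that $\varepsilon:=\|\A(0)\|_{H^1}+\|u\|_{L^\infty L^2}$ is small. Then there is a smooth gauge transformation $W$ such that $W\cdot A$ satisfies (\ref{12}) with $\delta=C\varepsilon$. For two such solutions,
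$$\|W(0)-W'(0)\|_{L^6}\lesssim\|\A(0)-\A'(0)\|_{L^2}\,.$$
\end{lemma}
\begin{proof}
This is the continuity argument of \cite{U}. Extend the potential to $t\in[-1,0]$ by $(1+t)\A(0)$. Along the whole path, $E=\partial_t\A$ and $B$ are $O(\varepsilon)$ in $L^2$. Start with $W(-1)=1$ and write $\hat A=W\cdot A$.

As long as $\dv\hat\A=0$ and $\hat\A$ is small in $H^1$, the equations (\ref{9}) and $\partial_t\hat\A=\mathbb P(\hat E-[\hat A_0,\hat\A])$ give
$$\|\nabla\hat\A\|_{L^2}+\|\nabla\hat A_0\|_{L^2}+\|\partial_t\hat\A\|_{L^2}\lesssim\varepsilon\,.$$
Thus $\|\hat\A\|_{H^1}\lesssim\varepsilon$ persists. The linearized gauge condition is $\phi\mapsto\nabla\phi+(1-\mathbb P)[\hat\A,\phi]$. By smallness and elliptic regularity, it maps $\{\phi\in L^6:\nabla\phi\in H^l\}$ isomorphically onto the gradients in $H^l$. So the implicit function theorem continues $W$. Elliptic regularity for $\Delta W=\dv(W\A)-\hat A_j\partial_jW$ bounds $\nabla W$ in every $H^l$, and $W$ extends up to $t=1$.

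At $t=0$ the map $V:=W'W^{-1}$ satisfies
$$\nabla V=(1-\mathbb P)\big((V-1)\hat\A-\hat\A'(V-1)+W'(\A'-\A)W^{-1}\big)\,.$$
Hence $\|V-1\|_{L^6}\lesssim\|\nabla V\|_{L^2}\lesssim\varepsilon\|V-1\|_{L^6}+\|\A'-\A\|_{L^2}$.
\end{proof}

We denote by $\mathbb B_r$ the ball of radius $r$ around $0\in\R^3$.

\begin{prop}
\label{local}
Given $\mathcal G$, there is $\delta_1>0$ with the following property. Let $A_n$ be smooth solutions in temporal gauge on $[0,1]\times\mathbb B_6$. Let their coefficients $\Gamma_n$ be smooth, with values in $\mathcal G$ and with speed of light at most $1$. Assume
$$\|\partial\Gamma_n\|_{L^2L^\infty}+\|u_n(0)\|_{L^2(\mathbb B_6)}\le\delta_1\,.$$
\begin{itemize}
\item[(a)] If $\Gamma_n$ converges uniformly and $(\A_n(0),u_n(0))$ converges weakly in $L^2$, then $(\A_n(t),u_n(t))$ converges weakly in $L^2(\mathbb B_2)$ for every $t\in[0,1]$.
\item[(b)] If moreover $\partial\Gamma_n$ converges in $L^1$ and $(\A_n(0),u_n(0))$ converges in $L^2$, then $(\A_n,u_n)$ converges in $C^0([0,1],L^2(\mathbb B_2))$.
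\end{itemize}
\end{prop}
\begin{proof}
Below, ``converges'' means weakly in case (a) and strongly in case (b), unless stated otherwise.

\smallskip
\noindent{\bf Step 1: A good gauge for the data.}
Apply (U) on $\mathbb B_5$ and let $a_n:=U_n\cdot\A_n(0)$. Then $\|a_n\|_{H^1}\lesssim\delta_1$, and $\nabla U_n=U_n\A_n(0)-a_nU_n$ is bounded in $L^2$. Along a subsequence, $U_n\to U$ in $L^2$, and $a_n$ tends weakly in $H^1$ to $a=U\cdot\lim\A_n(0)$.

Let $(U',a')$ be another such limit. Then $V:=U'U^{-1}$ satisfies $\nabla V=Va-a'V$. Both $a$ and $a'$ are orthogonal to all gradients. With $\bar V$ the mean value of $V$, we obtain
$$\|\nabla V\|_{L^2}^2\lesssim\delta_1\|V-\bar V\|_{L^6}\|\nabla V\|_{L^2}\,.$$
So $V$ is constant. After multiplying the $U_n$ by suitable constants in $G$, we may thus assume that the whole sequence $U_n$ converges strongly in $L^2$. Then $a_n$ converges weakly in $H^1$ and strongly in $L^4$, and $(y_n,b_n):=U_nu_n(0)U_n^{-1}$ converges in $L^2$.

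\smallskip
\noindent{\bf Step 2: Extension to $\R^3$.}
Choose cutoffs $\chi_1\in C_0^\infty(\mathbb B_5)$ and $\chi_2\in C_0^\infty(\mathbb B_4)$ with values in $[0,1]$, equal to $1$ on $\mathbb B_4$ and $\mathbb B_3$ respectively. With $r=|x|$ put
$$\Gamma_n^\ast:=\chi_1\Gamma_n+(1-\chi_1)\Gamma_n(0,0)\,,\qquad a_n^\ast:=\chi_1a_n\,,\qquad y_n^\ast:=\chi_2y_n+\psi_n\,x/r\,.$$
Here $\psi_n$ vanishes for $r\le3$ and solves, along each ray,
$$\big(\partial_r+[a_n^\ast\cdot x/r,\,\cdot\,]\big)(r^2\psi_n)=-r^2\nabla\chi_2\cdot y_n\,.$$
Then $(a_n^\ast,y_n^\ast)$ satisfies the constraint. For $r\ge5$ the function $r^2\psi_n$ is independent of $r$, so the new data belong to every $H^l$.

Parallel transport along rays is isometric. Hence $\|\psi_n\|_{L^2}\lesssim\|y_n\|_{L^2}$. The transports converge in measure, since their differences are bounded by $\int|a_n^\ast-a_m^\ast|\,dr$. Thus $y_n^\ast$ converges in $L^2(\R^3)$. The same holds for
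$$b_n^\ast=\chi_1b_n+\nabla\chi_1\times a_n+(\chi_1^2-\chi_1)Q(a_n)\,.$$

Let $A_n^\ast$ be the solution on $[0,1]\times\R^3$ given by (CS). It takes values in every $H^l$. Indeed, for large $|x|$ the data are small in these norms, and the classical local theory applies there. By (\ref{8}) we have $\|u_n^\ast\|_{L^\infty L^2}\lesssim\delta_1$. By finite propagation speed, $A_n^\ast=U_n\cdot A_n$ on $[0,1]\times\mathbb B_2$.

\smallskip
\noindent{\bf Step 3: Convergence in Coulomb gauge.}
If $\delta_1$ is small, then $\Gamma_n^\ast$ and its limit $\Gamma$ satisfy the assumptions of Section 3. Moreover $\hat A_n:=W_n\cdot A_n^\ast$ from Lemma \ref{coul} satisfies (\ref{12}). By that lemma $W_n(0)$ is a Cauchy sequence for the $L^6$ distance. Hence $\hat\A_n(0)$ converges weakly in $H^1$, and $\hat u_n(0)$ converges in $L^2$.

The time derivatives of $\hat\A_n$ and $\hat u_n$ are bounded in $L^\infty L^2$ and $L^\infty H^{-1}$. So along a subsequence, $(\hat\A_n,\hat u_n)$ converges weakly in $H^1\times L^2$, uniformly in $t$. The equation for $A_0$ in (\ref{9}) has only one solution in $\dot H^1$, by smallness. Therefore $\hat A_{n,0}(t)$ converges weakly in $\dot H^1$ for every $t$.

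By Rellich's theorem we can pass to the limit in all nonlinear terms. The limit $(\hat A,\hat u)$ is a solution as in Theorem \ref{Theorem2}. It is unique, so the whole sequence converges.

In case (b) we upgrade this to strong convergence. Let
$$e_n(t):=\int\Gamma_n^\ast(\hat u_n-\hat u)\cdot(\hat u_n-\hat u)\,dx\,.$$
Subtract (\ref{13}) for $\hat u$ from (\ref{13}) for $\hat u_n$. We have $(\partial_t\Gamma_n^\ast)\hat u\to(\partial_t\Gamma)\hat u$ in $L^1L^2$, as one sees by approximating $\hat u$ by bounded functions of compact support. Since $\hat u\in C^0L^2$, the weak convergence gives, uniformly in $t$,
$$e_n(t)=o(1)+\int_0^t\!\!\int(\partial_t\Gamma_n^\ast)(\hat u_n-\hat u)\cdot(\hat u_n-\hat u)\,dx\,dt\,.$$
By Gronwall's lemma, $\hat u_n\to\hat u$ in $C^0([0,1],L^2)$.

\smallskip
\noindent{\bf Step 4: Return to the temporal gauge.}
We have $\partial_tW_n=-\hat A_{n,0}W_n$. By unitarity, pointwise in $x$,
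$$|W_n-W_m|(t)\le|W_n-W_m|(0)+\int_0^t|\hat A_{n,0}-\hat A_{m,0}|\,dt\,.$$
Thus $W_n$ converges strongly in $C^0([0,1],L^2(\mathbb B_2))$. On $\mathbb B_2$ we have
$$u_n=(W_nU_n)^{-1}\hat u_n(W_nU_n)\,,\qquad\A_n(t)=\A_n(0)+\int_0^tE_n\,dt\,.$$
Both assertions follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Theorem1}]
The first assertion is Lemma \ref{dense}. For the rest it suffices to consider $t\ge0$.

Let smooth metrics $g_n$ converge weakly to $g$, and let smooth data converge weakly. Fix $T$ and a compact set $\Theta\subset\Sigma$. Choose a compact neighbourhood $\mathcal N$ of the part $t\ge0$ of the causal past of $[0,T]\times\Theta$ for $g$. This is possible by (G2). For large $n$, the corresponding set for $g_n$ lies in the interior of $\mathcal N$. Otherwise the Arzel\`a-Ascoli theorem would produce a causal curve for $g$ from $[0,T]\times\Theta$ to $\partial\mathcal N$ within $t\ge0$. By (CS), applied to the Cauchy development of the data, $A_n$ is therefore defined on $[0,T]\times\Theta$ for large $n$.

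The solution there does not change if we replace $g_n$ by $\chi g_n+(1-\chi)(-dt^2+h_\ast)$. Here $\chi\in C_0^\infty$ has values in $[0,1]$ and equals $1$ on $\mathcal N$, and $h_\ast$ is a complete Riemannian metric on $\Sigma$. The new metrics are again of the form (\ref{3}), and they converge in the same sense as before. Their speed of light is at most $\frac12$ with respect to a constant multiple of $h_\ast$. We use this multiple to measure distances.

Let $\Theta_R$ be the closed $R$-neighbourhood of $\Theta$, which is compact, and let $R=7(T+1)$. For large $n$ the solutions exist on $[0,T+1]\times\Theta_{R+1}$. By (\ref{8}) and Gronwall's lemma, $\|u_n(t)\|_{L^2(\Theta_{R+1})}$ is bounded there uniformly in $n$ and $t$.

Around each $x_0\in\Theta_R$ take a chart from a fixed finite atlas, composed with a linear map which makes the distance Euclidean at $x_0$. All the resulting $\Gamma_n$ take values in one compact convex set $\mathcal G$. Now rescale:
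$$A\mapsto rA(t_0+rt,rx)\,,\qquad u\mapsto r^2u(t_0+rt,rx)\,,\qquad\Gamma\mapsto\Gamma(t_0+rt,rx)\,.$$
This preserves the equations. It multiplies both $\|u\|_{L^2}$ and $\|\partial\Gamma\|_{L^2L^\infty}$ by $r^{1/2}$. Hence Proposition \ref{local} applies with one small $r$ for all $x_0\in\Theta_R$, all $t_0\in[0,T]$ and all large $n$.

It shows that convergence on $\Theta_{R'}$ at time $t_0$ implies convergence on $\Theta_{R'-7r}$ during $[t_0,t_0+r]$. After $\lceil T/r\rceil$ steps we find that $(\A_n(t),u_n(t))$ converges weakly in $L^2(\Theta)$ for all $t\in[0,T]$. If the metrics and the data converge strongly, then the convergence is strong and uniform in $t$.

For $(a,y)\in\mathcal P$ we define $(\A,u)$ as this strong limit. Interlacing two approximating sequences shows that it does not depend on the approximation, which is (i). Strong convergence in $L^2_{loc}$ allows us to pass to the limit in (\ref{4}), (\ref{6}), (\ref{7}) and (\ref{8}). In particular $\partial_t\A=E\in C^0(\R,L^2_{loc})$. The pairs $(\A_n(t),Y_n(t))$ are smooth data, so their limit belongs to $\mathcal P$. This proves (ii).

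For (iii) and (iv), exhaust the spacetime by compact sets. By (i), we can replace the $n$-th metric by a mollification, and the $n$-th data by smooth data, so that the following holds on the $n$-th compact set. The metric changes by at most $1/n$, uniformly and in $W^{1,1}$. The data and the solution change by at most $1/n$ in $L^2$, uniformly in time. Mollification preserves the local bounds for $\partial g_n$ in $L^2L^\infty$ up to constants.

The smooth metrics and data obtained in this way converge to $g$ and $(a,y)$, strongly in case (iii) and weakly in case (iv). Interlace them with a sequence as in (i). The convergence proved above then shows that their solutions tend to $(\A,u)$ in the asserted sense.
\end{proof}

\end{document}
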